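\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Optimal Deterministic Matching on the Line\\ and the Worst-Case Value of Excess Supply}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Drivers wait at arbitrary points of a line. Riders arrive one at a time at arbitrary points, and each must be given a driver at once, at a cost equal to the distance between them. We give a deterministic algorithm whose cost for $n$ riders is $O(\sqrt{\log n})$ times the \emph{ex post} optimum. This matches the lower bound of Peserico and Scquizzato and so determines the competitive ratio of online matching on the line. The best previous upper bound was $O(\log n)$, even with randomization. We also determine the value of excess supply. If the platform has $1+\epsilon$ times as many drivers as the benchmark at every location, the optimal ratio is $\Theta(\sqrt{\log(1/\epsilon)})$, whatever the size of the market. Randomization improves neither bound by more than a constant factor.
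\end{abstract}

\section{Introduction}

A ride-hailing platform must send a car to each passenger when the request comes in. A rental shop must hand each customer skis of about the right length. In both cases, the resource spent on this request may be the one that the next request needs. How much is lost by not knowing the future, and how much of the loss can be bought back with spare capacity?

\citet{AALS} studied these questions for drivers and riders drawn uniformly from an interval. They showed that a greedy platform with $(1+\epsilon)n$ drivers does far better than an omniscient platform with $n$ drivers. Their analysis depends on the randomness of the locations, and it does not treat the best online policy. We drop all distributional assumptions and determine, up to constant factors, how well the best online algorithm can do, with and without excess supply.

Without excess supply, this is the problem of \emph{online matching on the line}, which has been open since the 1990s \citep{KP98}. Its competitive ratio was known to lie between $\Omega(\sqrt{\log n})$ \citep{PS} and $O(\log n)$ \citep{GL,Rag}. We prove that the lower bound is the right one, and that a deterministic algorithm attains it.

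We then give the platform $1+\epsilon$ times as many drivers as the omniscient benchmark at each location. The same algorithm now has ratio $O(\sqrt{\log(1/\epsilon)})$, and we show that no algorithm does better. Any fixed surplus therefore removes the dependence on the size of the market, and the guarantee degrades very slowly as the surplus shrinks.

The proof combines two ideas. The first is averaging. The algorithm divides the line into intervals, called pools, and merges adjacent pools when it must. In each pool it keeps a robust average of the flow of riders close to zero. A merge is expensive only if the \emph{optimal} flow has different averages on the two pools. These differences are nearly orthogonal across length scales, so $L$ scales cost $\sqrt L$ times the optimum rather than $L$ times.

The second idea handles rounding. Flows are integers, so their averages cannot be set exactly to zero. Two adjacent pools may be rounded in opposite directions, and an adversary could exploit this once per scale. We use two rounding thresholds. Pools in a common window share a threshold, the window switches thresholds when it sees too many merges, and the size of the windows adapts to the input. Merges can then continue under both thresholds only where the optimal flow varies, and orthogonality pays for them again.

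\subsection{Related work}

Online metric matching was introduced by \citet{KP93} and \citet{KMV}, who showed that the deterministic ratio in general metrics is $2n-1$. On the line, the deterministic upper bound was lowered to $o(n)$ by \citet{ABNPS}, to $O(\log^2 n)$ by \citet{NR}, and to $O(\log n)$ by \citet{Rag}. A randomized $O(\log n)$ bound is due to \citet{GL}. The lower bound stood at $9.001$ \citep{FHK} until \citet{PS} raised it to $\Omega(\sqrt{\log n})$. \citet{AFT} proved an $\Omega(\log n)$ bound for deterministic algorithms that are local and symmetric; our algorithm is not local, because separate pools coordinate their rounding. A preprint of \citet{Wang} announced an $\Omega(\log n)$ bound for all algorithms. Later papers continue to list $\Omega(\sqrt{\log n})$ as the best known \citep{HI,Harada}, and Theorem~\ref{thm:balanced} is incompatible with the announced bound.

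Worst-case excess supply has been studied under the name of resource augmentation. \citet{KP00} obtained a constant ratio in general metrics by doubling the capacity of every location, and \citet{AAP} showed that tripling suffices for greedy. \citet{CPU} obtained polylogarithmic ratios with one extra server per location, deterministically on hierarchically separated trees and with randomization in general metrics. We know of no earlier tight bound as a function of a small surplus $\epsilon$.

The stochastic model of \citet{AALS} is now well understood. \citet{Kanoria} found the optimal costs in every dimension, and \citet{BFP} and \citet{YY} gave tight analyses of greedy. For i.i.d.\ riders, constant ratios are known on trees \citep{GGPW} and in all metrics \citep{FMV,FK}. These results do not cover adversarial locations.

Several of our tools have precedents. Merging intervals, sorted into levels by length, are central to the analysis of \citet{Rag}. \citet{MN} and \citet{Harada} group such levels into blocks to limit the number of reassignments when recourse is allowed, and Harada balances the block size to get $O(\sqrt{\log n})$ amortized recourse. Our pools resemble those of the pool-adjacent-violators algorithm for isotonic regression \citep{Ayer}. Simulating reassignments by irrevocable matches is standard; see \citet{BBGN}. Our lower bound adapts the instance of \citet{PS}.

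\section{Model and Main Results}

\subsection{Spatial setting and the benchmark}

There are finitely many drivers on the real line. The \emph{platform} has $S(x)$ drivers at the point $x$, and the \emph{benchmark} has $c(x)$, where
\[
S(x)\ge(1+\epsilon)\,c(x)\qquad\text{for all }x
\]
and $\epsilon\in[0,1]$ is the \emph{excess supply}. The platform knows $S$. Riders $r_1,\dots,r_n$, with $n\le\sum_x c(x)$, arrive at arbitrary points in an arbitrary order. The platform must match each rider on arrival, irrevocably, to an unused driver, and it pays the distance between them. No rider ever waits. The platform does not know $n$.

Let $\OPT$ be the least cost of matching all the riders to the benchmark's drivers. An algorithm is \emph{$\alpha$-competitive} if its cost is at most $\alpha\cdot\OPT$ on every input. For a randomized algorithm we use the expected cost on a fixed input.

The extra drivers stand at the same locations as the benchmark's, whereas in \citet{AALS} they are fresh random points. Some restriction of this kind is needed in the worst case, since drivers placed far from every rider are useless.

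\subsection{The optimal ratio without extra drivers}

Our first result takes $\epsilon=0$ and $S=c$. The number of drivers may be any number that is at least $n$.

\begin{theorem}\label{thm:balanced}
There is a deterministic algorithm for online matching on the line that is $O(\sqrt{\log n})$-competitive for all $n\ge2$.
\end{theorem}

\citet{PS} proved that every randomized algorithm has ratio $\Omega(\sqrt{\log n})$ on inputs with $n=2^i-1$ riders and equally many drivers. So the deterministic and the randomized competitive ratios are both $\Theta(\sqrt{\log n})$.

\subsection{The value of extra drivers}

With excess supply, $1/\epsilon$ takes the place of the market size.

\begin{theorem}\label{thm:excess}
Let $0<\epsilon\le1/2$.
\begin{enumerate}
\item There is a deterministic $O(\sqrt{\log(1/\epsilon)})$-competitive algorithm.
\item Every randomized algorithm has competitive ratio $\Omega(\sqrt{\log(1/\epsilon)})$ on inputs with $S(x)=\lceil(1+\epsilon)c(x)\rceil$.
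\end{enumerate}
The implied constants are absolute.
\end{theorem}

The upper bound does not depend on the number of riders, the number of locations, or the distances between them. We have not optimized the constants, and we make no claim about running time.

\subsection{What if each location has just one extra driver?}

\citet{CPU} consider a platform that has one more driver than the benchmark at each occupied location. On the line, Theorem~\ref{thm:excess} settles this case too.

\begin{corollary}
Suppose that the benchmark has at most $\bar c\ge2$ drivers at each location, and the platform has one more at each of these locations. The optimal competitive ratio is $\Theta(\sqrt{\log\bar c})$.
\end{corollary}

\begin{proof}
Take $\epsilon=1/\bar c$. Then $\lceil(1+\epsilon)c\rceil=c+1$ for $1\le c\le\bar c$, which gives the upper bound. The instance in Section~\ref{sec:lower} has exactly $\lceil1/\epsilon\rceil=\bar c$ benchmark drivers at each location, which gives the lower bound.
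\end{proof}

\section{The Algorithm}\label{sec:alg}

Section~\ref{sec:flow} reduces the problem to maintaining a flow. Section~\ref{sec:pools} describes how the algorithm changes the flow, and Section~\ref{sec:wards} describes how it chooses its rounding thresholds. Until Section~\ref{sec:finish}, all positions are integers. The algorithm has one parameter, a power of two $k\ge2$. A \emph{dyadic interval} is an interval $[i2^l,(i+1)2^l]$ with $i,l\in\Z$, and $|E|$ is the length of a set $E$.

\subsection{A flow representation}\label{sec:flow}

A \emph{flow} is an integer-valued function $z$ on the line that is constant on each segment $(x,x+1)$, $x\in\Z$, and vanishes outside a bounded set. Its value is the net number of riders carried from left to right. If $R(x)$ riders have arrived at the integer $x$, the \emph{stock} of drivers at $x$ is
\[
h(x)=S(x)-R(x)-z(x-)+z(x+).
\]
The flow is \emph{feasible} if every stock is nonnegative. We allow $h(x)>S(x)$.

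\begin{lemma}\label{lem:lazy}
Suppose that flows $z_0=0,z_1,z_2,\dots$ are chosen online and that $z_t$ is feasible for the first $t$ riders. Then the riders can be matched online at total cost at most $\sum_t\int|z_t-z_{t-1}|$.
\end{lemma}

\begin{proof}
Let $H_t$ be the multiset with $h(x)$ copies of each point $x$ under $z_t$, and let $G_t$ be the multiset of drivers still unused after $t$ matches. Let $\Delta$ denote the least cost of a perfect matching between two multisets of equal size. The counting functions of $H_t+\{r_t\}$ and $H_{t-1}$ differ by $z_t-z_{t-1}$, so $\Delta(H_{t-1},H_t+\{r_t\})=\int|z_t-z_{t-1}|$. Give $r_t$ its partner in an optimal matching between $H_t+\{r_t\}$ and $G_{t-1}$. By the triangle inequality, this costs at most
\[
\Delta(G_{t-1},H_{t-1})+\int|z_t-z_{t-1}|-\Delta(G_t,H_t).
\]
Sum over $t$ and use $G_0=H_0$.
\end{proof}

So it suffices to maintain a feasible flow with small \emph{movement}, by which we mean the total $L^1$ norm of all changes made to it.

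\subsection{Pools}\label{sec:pools}

The algorithm keeps a flow $z$, initially zero, and a partition of the line into \emph{pools}, initially the unit segments. The endpoints of pools are called \emph{junctions}. Pools can merge but never split.

The \emph{level} of a pool $P$ is $j=\lceil\log_2|P|\rceil$. Its \emph{core} is the union of the dyadic intervals of length $2^{j-6}$ that lie in $P$ at distance at least $2^{j-6}$ from its endpoints. Since $2^{j-6}<|P|/32$, the core is an interval of length more than $7|P|/8$.

The \emph{distribution} of an integer-valued step function $g$ on an interval is the sequence $F=(F(u))_{u\in\Z}$, where $F(u)$ is the fraction of the interval on which $g>u$. Its \emph{trimmed mean} is
\[
T(F)=\sum_{u\in\Z}\big(\omega(F(u))-\one\{u<0\}\big),\qquad
\omega(p)=\min\Big\{1,\max\Big\{0,\frac{8p-1}{6}\Big\}\Big\}.
\]
This is the mean after the lowest and highest eighth of the values are discarded. Write $T_P(g)$ for the trimmed mean of $g$ on the core of $P$. The map $T_P$ is monotone and commutes with adding an integer constant. Because $\omega$ is $4/3$-Lipschitz,
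\begin{equation}\label{eq:influence}
|T_P(g)-T_P(g')|\le\frac{32}{21\,|P|}\int_P|g-g'|.
\end{equation}

The \emph{error} of a pool is $e(P)=T_P(z)$. Each pool also has a \emph{color} $\theta(P)\in\{-1/4,1/4\}$, initially $1/4$. It is \emph{centered} if $|e(P)-\theta(P)|\le9/16$. There are two ways to change the flow on a pool $P=[x_1,x_2]$.
\begin{itemize}
\item A \emph{shift} adds $1$ or $-1$ to $z$ on all of $P$. It changes only the stocks at $x_1$ and $x_2$. To \emph{center} $P$, shift its error toward $\theta(P)$ until it is centered.
\item A \emph{carry} takes one rider from an interior point $x$ to the nearer endpoint. That is, it subtracts $1$ from $z$ on $(x_1,x)$ or adds $1$ on $(x,x_2)$. This raises $h(x)$ by one and lowers the stock at that endpoint by one. To \emph{settle} $P$, carry riders until no interior stock is negative, and then center $P$.
\end{itemize}

When a rider arrives in the interior of a pool, the algorithm settles that pool. Then, as long as some junction has negative stock, it holds a \emph{contest} at the leftmost such junction $x$. Throughout, $P$ denotes the shorter of the two pools that meet at $x$ (the left one if they tie), and $P'$ denotes the other. A contest has two steps.
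\begin{enumerate}
\item If the contest has a \emph{ward}, as defined in Section~\ref{sec:wards}, give both pools the color of the ward and center them.
\item If $h(x)$ is still negative, \emph{merge} the two pools into $U=P\cup P'$. Give $U$ the color of $P'$ and settle it. The \emph{weight} of this merge is $|P|$.
\end{enumerate}
Interior stocks are never positive. At the start of each contest they are all zero, and every pool is centered. When no contest remains, the flow is feasible.

\subsection{Districts and wards}\label{sec:wards}

Consider a contest in which $P$ has level $j\ge1$, and let $g\ge1$ be an integer. The \emph{$g$-cell} of the contest is the dyadic interval of length $2^{g\lceil j/g\rceil}$ that contains $P\cup P'$, if there is one. Contests with $j=0$ have no cells.

The $k$-cell of a contest is its \emph{district}. At any time, a district $Q$ has a parameter $b\in\{1,2,4,\dots,k\}$. The \emph{ward} of a contest with district $Q$ is its $(k/b)$-cell. A contest without a district has no ward. The following rules set the parameters and the colors.

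\paragraph{Districts.} The \emph{area} $a(Q)$ is the length of the union of all pools that have taken part in contests with district $Q$, including the current contest. The history of $Q$ is divided into \emph{stages}. Each stage has a fixed $b$ and a counter, which sums the weights of the merges in $Q$ during the stage.
\begin{itemize}
\item At the start of the first contest in $Q$, and of each contest that increases $\lceil\log_2a(Q)\rceil$, a new stage begins with $b=1$.
\item If the counter is at least $10\,b\,a(Q)$ after a merge, the stage is \emph{complete}, and a new stage begins with $b$ doubled.
\end{itemize}
We will see that a stage with $b=k$ is never complete.

\paragraph{Wards.} All wards of $Q$ start afresh in each stage. A ward $W$ has a color, initially $1/4$, and a counter, initially zero. Its area $a(W)$ is the length of the union of the pools that have taken part in its contests during the stage. Each merge in $W$ adds its weight to the counter. If the counter is then at least $a(W)$, the ward switches its color and resets the counter. The periods between switches are called \emph{epochs}.

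This completes the description of the algorithm. Both upper bounds will follow from the next statement.

\begin{proposition}\label{prop:main}
Let $N=\min\{n,1/\epsilon\}$, with $N=n$ if $\epsilon=0$. On integer inputs the algorithm holds finitely many contests, and its movement is
\[
O\Big(k+\frac{\log(2N)}{k}\Big)\cdot\OPT.
\]
\end{proposition}

\section{Analysis of the Algorithm}

Section~\ref{sec:scales} collects estimates for the optimal flow. Section~\ref{sec:movement} bounds the movement in terms of the merges, Section~\ref{sec:merges} bounds the merges, and Section~\ref{sec:finish} proves the upper bounds. We write $A\lesssim A'$ if $A$ is at most an absolute constant times $A'$.

If $\OPT=0$, no stock is ever negative and nothing moves, so assume $\OPT>0$. Fix an optimal matching for the benchmark. Let $z^*$ be its flow, and let $h^*$ be the platform's stocks under $z^*$ after all $n$ arrivals. Then
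\[
\int|z^*|\le\OPT,\qquad h^*(x)\ge\epsilon\,c(x).
\]

Stop the algorithm after any finite number of contests, or at its end, and call the pools at that moment \emph{final}. All sums below refer to this part of the run. The \emph{value} of a pool is $v(P)=T_P(z^*)$. Define
\[
M_1=\sum_{\text{merges}}|P|,\qquad M_2=\sum_{\text{merges}}|P|\cdot|v(P)-v(P')|,\qquad M=M_1+M_2.
\]
Let $C$ be the total length of the pools whose color is changed in step~1 of a contest, counted with multiplicity.

\subsection{The optimal flow at different scales}\label{sec:scales}

For a dyadic interval $I$, let $F_I$ be the distribution of $z^*$ on $I$. For a pool $P$, let $F_P$ be its distribution on the \emph{core} of $P$. For $l\in\Z$ and almost every point $y$, let $f_l(y)=F_I$, where $I$ is the dyadic interval of length $2^l$ that contains $y$. We measure differences of distributions in the norm $\|\cdot\|$ of $\ell_2(\Z)$. Put
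\[
E_l=\int\|f_l-f_{l-1}\|^2,\qquad \delta_l(y)=\max_{I,I'}\|F_I-F_{I'}\|,
\]
where the maximum is over dyadic intervals inside $[y-2^{l+1},y+2^{l+1}]$ with lengths between $2^{l-7}$ and $2^l$.

\begin{lemma}\label{lem:energy}
If $Q$ is a dyadic interval of length $2^q$ and $l_1\le l_2\le q$, then
\begin{equation}\label{eq:orth}
\int_Q\|f_{l_1}-f_{l_2}\|^2=\sum_{l_1<l\le l_2}\int_Q\|f_l-f_{l-1}\|^2.
\end{equation}
Moreover, $\sum_lE_l\le\OPT$ and $\sum_l\int\delta_l^2\lesssim\OPT$.
\end{lemma}

\begin{proof}
Let $\varphi(y)=(\one\{z^*(y)>u\}-\one\{0>u\})_{u\in\Z}$. Then $\|\varphi(y)\|^2=|z^*(y)|$. Up to a fixed sequence, $F_I$ is the average of $\varphi$ over $I$. The first two claims are therefore the orthogonality of dyadic martingale differences.

For the third, let $\Delta_J=F_J-F_{\hat J}$, where $\hat J$ is the dyadic parent of $J$. Thus $\sum_J|J|\,\|\Delta_J\|^2=\sum_lE_l$. Let $I,I'$ be adjacent dyadic intervals of equal length, with common endpoint $x$. Then $F_I-F_{I'}$ is a signed sum of the $\Delta_J$ over the dyadic intervals $J$ with $|J|\ge|I|$ that have $x$ as an endpoint. There are at most two such $J$ of each length. By Cauchy--Schwarz,
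\[
|I|\,\|F_I-F_{I'}\|^2\lesssim\sum_J\sqrt{|I|\,|J|}\;\|\Delta_J\|^2.
\]
Sum over all such pairs $I,I'$. A given $J$ occurs for two pairs of each length up to $|J|$, so the total is $\lesssim\OPT$. Finally, each distribution in the definition of $\delta_l(y)$ is an average of distributions on intervals of length $2^{l-7}$. Hence $\delta_l(y)^2$ is at most a constant times the sum of $\|F_I-F_{I'}\|^2$ over the $O(1)$ adjacent pairs of that length near $y$.
\end{proof}

The \emph{spread} of a distribution is $s(F)=\sum_u\min\{F(u),1-F(u)\}^2$.

\begin{lemma}\label{lem:trim}
For distributions $F$ and $F'$:
\begin{enumerate}
\item[(a)] $s(F)\le2s(F')+2\|F-F'\|^2$;
\item[(b)] $|T(F)-T(F')|\lesssim\big(\sqrt{s(F)}+\|F-F'\|\big)\,\|F-F'\|$;
\item[(c)] if $s(F)<1/64$, then $T(F)$ is an integer.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $p\mapsto\min\{p,1-p\}$ is $1$-Lipschitz. For (b), if $\omega(F(u))\ne\omega(F'(u))$, then $\min\{F(u),1-F(u)\}\ge1/16$ or $|F(u)-F'(u)|\ge1/16$. There are at most $256(s(F)+\|F-F'\|^2)$ such $u$, and Cauchy--Schwarz applies. In (c), every $\omega(F(u))$ is $0$ or $1$.
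\end{proof}

Write $s_l=s(f_l)$ and $\gamma_l=(\sqrt{s_l}+\delta_l)\delta_l$. Note that $s_l=0$ for $l\le0$. Suppose that a pool $P$ has level $l$ or $l-1$ and lies inside $[y-2^{l+1},y+2^{l+1}]$. Then $F_P$ is an average of distributions that occur in the definition of $\delta_l(y)$, so
\begin{equation}\label{eq:local}
\|F_P-f_l(y)\|\le\delta_l(y),\qquad|v(P)-T(f_l(y))|\lesssim\gamma_l(y).
\end{equation}
In the same way, $|T(f_{l-1})-T(f_l)|\lesssim\gamma_l$.

Let $X_l$ be the union of the final pools of level at least $\max\{l,1\}$. We will bound everything in terms of
\[
V=\sum_{l\ge1}\int_{X_l}s_l\qquad\text{and}\qquad B=k\cdot\OPT+V/k.
\]
Since $\sqrt{s_l}\,\delta_l\le s_l/k+k\delta_l^2$, Lemma~\ref{lem:energy} gives
\begin{equation}\label{eq:gamma}
\sum_{l\ge0}\int_{X_l}\gamma_l\lesssim B.
\end{equation}

\subsection{From movement to merges}\label{sec:movement}

Let $D=z^*-z$, and let $w(x)$ be $h^*(x)$ plus the number of riders still to arrive at $x$. By the definition of stocks,
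\[
D(x+)-D(x-)=w(x)-h(x).
\]
Interior stocks are never positive, so \emph{$D$ is nondecreasing on every pool}. Put $\bar D(P)=v(P)-e(P)$. Because $T_P$ is monotone and commutes with adding integers, $\bar D(P)$ lies between the least and the greatest value of $D$ on the core of $P$.

The next lemma is the reason for using colors. It says that two pools of the same color cannot merge when both values are close to a number that this color rounds unambiguously.

\begin{lemma}\label{lem:disagree}
Consider a merge of $P$ and $P'$.
\begin{enumerate}
\item[(a)] If $v(P')$ is an integer, then $|v(P)-v(P')|\ge3/16$.
\item[(b)] If both pools have color $\theta$, and $v_0$ is at distance at least $1/4$ from $\theta+\frac12+\Z$, then $v(P)$ or $v(P')$ differs from $v_0$ by at least $3/16$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_1$ be the left pool, $P_2$ the right pool, and $x$ their junction. Put $i=D(x-)\in\Z$. Since $h(x)<0$, we have $D(x+)\ge i+1$. Hence $\bar D(P_1)\le i$ and $\bar D(P_2)\ge i+1$. Both pools are centered, so
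\[
v(P_1)\le i+\theta(P_1)+\tfrac9{16},\qquad v(P_2)\ge i+\theta(P_2)+\tfrac7{16}.
\]
In particular $v(P_1)\le i+13/16$ and $v(P_2)\ge i+3/16$, which gives (a). For (b), put $\kappa=i+\theta+1/2$. Then $v(P_1)\le\kappa+1/16$ and $v(P_2)\ge\kappa-1/16$, while $|v_0-\kappa|\ge1/4$.
\end{proof}

When a point $x$ ceases to be a junction, place $w(x)-h(x)$ \emph{tokens} on it. Remove one whenever a rider is carried from $x$. An arrival at $x$ lowers both $w(x)$ and $h(x)$ by one, so the number of tokens on $x$ always equals the jump of $D$ there. In particular, it is always at least $\epsilon c(x)$.

The \emph{depth} of a token is its distance to the nearest junction. Depths never decrease. Let $\Psi$ be the sum of the last depths of all tokens, taken at removal or when the run stops. The movement caused by carries is at most $\Psi$.

\begin{lemma}\label{lem:tokens}
$\Psi\lesssim M$.
\end{lemma}

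\begin{proof}
Depths change only at merges, and we regard new tokens as having depth zero just before the merge. Use the notation of the previous proof. A token strictly between the midpoints of $P_1$ and $P_2$ gains at most $|P|$ in depth, and the other tokens gain nothing.

Let $N_1$ be the number of tokens strictly between the midpoint of $P_1$ and $x$. On $P_1$,
\[
z^*=z+D\le z+D(x-)-N_1+N_1\cdot\one_{\text{right half of }P_1}.
\]
Apply $T_{P_1}$ and \eqref{eq:influence} to get $\bar D(P_1)\le D(x-)-5N_1/21$. Symmetrically, $\bar D(P_2)\ge D(x+)+5N_2/21$, where $N_2$ counts the tokens strictly between $x$ and the midpoint of $P_2$. So the number of tokens strictly between the midpoints is at most
\[
\tfrac{21}5\big(\bar D(P_2)-\bar D(P_1)\big)\le\tfrac{21}5\big(|v(P)-v(P')|+2\big),
\]
because both pools are centered. Multiply by $|P|$ and sum over the merges.
\end{proof}

\begin{lemma}\label{lem:movement}
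The movement of the algorithm is $\lesssim M+C+B$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tokens}, it remains to bound the shifts. Consider the potential
\[
\Gamma=\sum_{\text{pools }P}|P|\cdot\max\big\{0,\;|e(P)-\theta(P)|-\tfrac14\big\},
\]
which starts at zero. A shift of $P$ occurs only when $|e(P)-\theta(P)|>9/16$. It causes movement $|P|$ and lowers $\Gamma$ by at least $|P|/8$. So it suffices to bound the increases of $\Gamma$.

A carry over distance $d$ raises $\Gamma$ by at most $2d$, by \eqref{eq:influence}. Recoloring a pool raises it by at most half the length of the pool. A merge, before $U$ is settled, raises it by at most
\[
|P|+|U|\cdot|e(U)-e(P')|.
\]
The second term vanishes unless $U$ and $P'$ have different cores. Call such a merge a \emph{refresh}.

Each point is interior to at most $65$ pools of a given level $l$ that are created by refreshes. Indeed, after the point enters its first pool of level $l$, that pool can grow within level $l$ only as the longer side of a merge. Each refresh then adds to its core at least one of at most $64$ intervals.

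Consider a refresh that creates a pool $U$ of level $l$. Then $P'$ has level $l$ or $l-1$, and
\[
|e(U)-e(P')|\le|v(U)-v(P')|+|\bar D(U)-\bar D(P')|.
\]
By \eqref{eq:local}, $|U|\cdot|v(U)-v(P')|\lesssim\int_U\gamma_l$. These terms sum to $O(B)$ by \eqref{eq:gamma}. The difference $|\bar D(U)-\bar D(P')|$ is at most the number of tokens in the convex hull of the two cores, and each of these tokens has depth at least $2^{l-7}$. Charge $|U|\le2^l$ to each of them. A token is charged $O(1)$ times per level, and only at levels where $2^{l-7}$ is at most its last depth. So these charges sum to $O(\Psi)$.
\end{proof}

\subsection{Bounding the merges}\label{sec:merges}

In a merge, write $j\le j'$ for the levels of $P$ and $P'$. We will use the following observation twice:
\begin{equation}\label{eq:twice}
\text{for fixed $y$ and $l$, at most two merges have $y\in P$ and $j\le l\le j'$.}
\end{equation}
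Here $y$ is not an integer. After the first such merge, the pool containing $y$ has level at least $l$. The second at least doubles its length, so its level then exceeds $l$.

\begin{lemma}\label{lem:M2}
$M_2\lesssim B$.
\end{lemma}

\begin{proof}
For $y\in P$, compare $v(P)$ with $T(f_j(y)),\dots,T(f_{j'}(y))$ and then with $v(P')$. By \eqref{eq:local}, $|v(P)-v(P')|\lesssim\sum_{l=j}^{j'}\gamma_l(y)$. Also, $y\in X_l$ for these $l$. Integrate over $y\in P$, sum over the merges, and use \eqref{eq:twice} and \eqref{eq:gamma}.
\end{proof}

Bounding $M_1$ takes more work. For $i\ge0$, let $A_i$ be the union of all pools that ever exist with a level in $(ik,(i+1)k]$. We first show that we can afford a fixed charge, and a charge for spread, once per block of $k$ levels.

\begin{lemma}\label{lem:active}
$\displaystyle\sum_{i\ge0}\int_{A_i}\big(1+s_{(i+1)k}\big)\lesssim B$.
\end{lemma}

\begin{proof}
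Fix $i$. Put $q=(i+1)k$ and $\mathcal E_i=\sum_{(i-1)k<l\le q}E_l$, so that $\sum_i\mathcal E_i\le2\,\OPT$. For $(i-1)k<l\le ik$ we have $A_i\subseteq X_l$ and $s_q\le2s_l+2\|f_l-f_q\|^2$. Averaging over these $l$ and using \eqref{eq:orth} gives
\[
\int_{A_i}s_q\le\frac2k\sum_{(i-1)k<l\le ik}\int_{X_l}s_l+2\mathcal E_i.
\]
The sum over $i$ is $O(B)$.

It remains to bound $|A_i|$. The set $A_i$ is a union of maximal pools $P_0$ with disjoint interiors, each of length at least $2$. Starting from $P_0$, undo merges one at a time, always passing to the longer side, until the length is at most $|P_0|/2$. The shorter sides of these merges have disjoint interiors and total length at least $|P_0|/2$. Each longer side has length more than $|P_0|/4$, so its level $j'$ lies in $((i-1)k,q]$. By Lemmas~\ref{lem:trim}(c) and~\ref{lem:disagree}(a), each of these merges satisfies $1\lesssim|v(P)-v(P')|+s(F_{P'})$. Hence, for $y\in P$,
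\[
1\lesssim|v(P)-v(P')|+s_q(y)+\|f_{j'}(y)-f_q(y)\|^2+\delta_{j'}(y)^2.
\]
Integrating over the shorter sides, for all $P_0$, gives
\[
|A_i|\lesssim\sum_{\text{these merges}}|P|\cdot|v(P)-v(P')|+\int_{A_i}s_q+k\mathcal E_i+\sum_{(i-1)k<l\le q}\int\delta_l^2.
\]
A merge is used for at most two values of $i$, since the levels of $U$ and $P_0$ differ by at most one. Sum over $i$ and apply Lemmas~\ref{lem:energy} and~\ref{lem:M2}.
\end{proof}

Next we bound the merges that cross the boundary of a cell.

\begin{lemma}\label{lem:cross}
Fix $g\ge1$ and $i\ge0$. Consider any set of merges that have no $g$-cell and whose shorter pools have levels in $(ig,(i+1)g]$. Their total weight is at most three times the length of the union of their shorter pools.
\end{lemma}

\begin{proof}
Let $L=2^{(i+1)g}$. Each shorter pool has length at most $L$, so it has at most one multiple of $L$ in its interior.

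A pool with no such multiple lies in a dyadic interval of length $L$, and after its merge no pool containing it does. So the shorter pools of this kind have disjoint interiors.

The shorter pools with a given multiple of $L$ in their interior are nested, and each is at least twice as long as the one before. Their lengths sum to at most twice the length of the longest. The longest pools for different multiples have disjoint interiors.
\end{proof}

For a ward $W$, at least one of the two colors $\theta$ puts $T(F_W)$ at distance at least $1/4$ from $\theta+\frac12+\Z$. Fix such a color and call it \emph{right} for $W$. A merge is a \emph{witness} if it takes place in a ward that currently has its right color. The rules of Section~\ref{sec:wards} let us charge the other merges to witnesses and to area.

\begin{lemma}\label{lem:district}
Let $Q$ be a district of length $2^{(i+1)k}$, and put $\sigma=1+s(F_Q)$. Let $Y(Q)$ be the weight of the witnesses in $Q$ during stages with $b\ge\sigma$. The weight of all merges in $Q$, plus the length recolored in its contests, is $\lesssim\sigma\,|A_i\cap Q|+Y(Q)$.
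\end{lemma}

\begin{proof}
Fix a stage with parameter $b$. Let $K$ be the weight of its merges and $Y$ the weight of its witnesses. Its wards have $b$ possible lengths, so $\sum_Wa(W)\le b\,a(Q)$.

\emph{Merges in one stage.} By Lemma~\ref{lem:cross} with $g=k/b$, the merges without a ward have weight at most $3b\,a(Q)$.

Now consider a ward $W$. Each epoch has weight at most $2a(W)$, and an epoch that ends with a switch has weight at least $a(W)$, where the area is measured at the end of the epoch. Areas only grow. With at most one exception, each epoch of the wrong color is followed by an epoch of the right color that ends with a switch. So the merges in $W$ weigh at most $2a(W)$ plus three times the weight of its witnesses. Altogether,
\[
K\le5b\,a(Q)+3Y.
\]
A complete stage has $K\ge10b\,a(Q)$, and therefore $K\le6Y$. When $b=k$ there are no wards, because $|P\cup P'|>2^j$. Such a stage has $Y=0$ and is never complete.

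\emph{Recoloring in one stage.} A ward $W$ recolors each point at most once per epoch. To see this, consider two contests of the same epoch that involve a point $y$. In between, the pool containing $y$ lies in $W$, and its level is among the $k/b$ levels up to $\log_2|W|$. Any contest with a ward that involves this pool has ward $W$, and so does any merge in which it is the shorter side. So the pool keeps the color of $W$. Hence an epoch recolors length at most $a(W)$, and the stage recolors length at most $K+b\,a(Q)$.

\emph{Summing over stages.} Group the stages by the value of $\Lambda=2^{\lceil\log_2a(Q)\rceil}$. In one group, $b$ runs through $1,2,4,\dots$, and all stages but the last are complete. Every stage has $K\le11b\Lambda$, so its merges and recolorings total $O(b\Lambda)$. The last stage has $b=1$ or twice the previous $b$. So the group totals
\[
O\Big(\Lambda+\sum_{\text{complete stages}}b\Lambda\Big).
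\]
The stages with $b<\sigma$ contribute $O(\sigma\Lambda)$. Every complete stage satisfies $5b\Lambda\le K\le6Y$, which handles those with $b\ge\sigma$. Finally, the values of $\Lambda$ sum to at most $4a(Q)\le4|A_i\cap Q|$.
\end{proof}

\begin{lemma}\label{lem:M1}
$M_1+C\lesssim B$.
\end{lemma}

\begin{proof}
Merges whose shorter pool is a unit segment weigh at most $\sum_i|A_i|$. By Lemma~\ref{lem:cross} with $g=k$, the other merges without a district weigh at most $3\sum_i|A_i|$. All recolorings take place in districts. By Lemmas~\ref{lem:active} and~\ref{lem:district}, it now suffices to prove $\sum_QY(Q)\lesssim k\cdot\OPT$.

Fix a district $Q$ of length $2^q$, with $q=(i+1)k$, and let $\sigma=1+s(F_Q)$. Let $l^{(b)}$ be $l$ rounded up to a multiple of $k/b$. Consider a witness with ward $W$ in a stage with $b\ge\sigma$. By Lemma~\ref{lem:disagree}(b), one of its two pools, say $P^\circ$ of level $l$, has $|T(F_{P^\circ})-T(F_W)|\ge3/16$. Note that $|W|=2^{l^{(b)}}$. We claim that
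\[
1\lesssim\sigma\|F_{P^\circ}-F_W\|^2+\|F_{P^\circ}-F_Q\|^2.
\]
This is clear if either norm is at least $1$. Otherwise $s(F_{P^\circ})\le2\sigma$ by Lemma~\ref{lem:trim}(a), and the claim follows from Lemma~\ref{lem:trim}(b).

Since $\sigma\le b\le k$, the claim and \eqref{eq:local} give, at every point of the shorter pool $P$,
\[
1\lesssim k\delta_l^2+\|f_l-f_q\|^2+\sigma\|f_l-f_{l^{(b)}}\|^2.
\]
Integrate over $P$ and sum over the witnesses. By \eqref{eq:twice},
\[
Y(Q)\lesssim\sum_{ik<l\le q}\int_Q\Big(k\delta_l^2+\|f_l-f_q\|^2+\sigma\sum_{b\ge\sigma}\|f_l-f_{l^{(b)}}\|^2\Big),
\]
where $b$ ranges over powers of two up to $k$. Put $E(Q)=\sum_{ik<l\le q}\int_Q\|f_l-f_{l-1}\|^2$. By \eqref{eq:orth},
\[
\sum_{ik<l\le q}\int_Q\|f_l-f_q\|^2\le kE(Q),\qquad\sum_{ik<l\le q}\int_Q\|f_l-f_{l^{(b)}}\|^2\le\frac kb\,E(Q).
\]
Since $\sigma\sum_{b\ge\sigma}1/b\le2$, we obtain $Y(Q)\lesssim kE(Q)+k\sum_{ik<l\le q}\int_Q\delta_l^2$. Sum over all districts and apply Lemma~\ref{lem:energy}.
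\end{proof}

\subsection{Proof of the upper bounds}\label{sec:finish}

So far, neither the number of riders nor the excess supply has played a role. They enter only through $V$, which counts the scales at which each optimal match is visible.

\begin{lemma}\label{lem:V}
$V\lesssim\OPT\cdot\log_2(2+NM/\OPT)$.
\end{lemma}

\begin{proof}
Call a dyadic interval $I$ \emph{deep} if it lies in a final pool at distance at least $|I|$ from its endpoints. Let $l\ge1$ and $y\in X_l$. Some interval of length $2^{l-1}$ inside a final pool contains $y$, and its middle half contains a deep interval $I$ of length $2^{l-3}$. Then $s_l(y)\le2s(F_I)+2\delta_l(y)^2$. Each $I$ serves a set of points $y$ of length $O(|I|)$. Hence
\[
V\lesssim\OPT+\sum_{I\text{ deep}}|I|\,s(F_I).
\]

The optimal matches with no endpoint in the interior of $I$ contribute an integer constant $\kappa$ to $z^*$ on $I$. Also,
\[
s(F_I)\le\sum_u\big|F_I(u)-\one\{\kappa>u\}\big|=\frac1{|I|}\int_I|z^*-\kappa|.
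\]
So $|I|\,s(F_I)$ is at most the sum of $\min\{\lambda,|I|\}$ over the optimal matches with an endpoint interior to $I$, where $\lambda$ is the length of the match.

Consider a match of length $\lambda>0$ whose driver is at distance $d$ from the nearest final junction. One of its endpoints lies in a deep interval $I$ only if $|I|\le d+\lambda$. It therefore contributes $O(\lambda\log_2(2+d/\lambda))$ in total. The lengths $\lambda$ sum to $\OPT$, so Jensen's inequality gives
\[
V\lesssim\OPT\cdot\log_2\Big(2+\frac{\sum d}{\OPT}\Big).
\]

Every pool has length at most $1+M_1$, so $d\le M$ and $\sum d\le nM$. If $\epsilon>0$, we have a second bound. At most $c(x)$ optimal matches use a driver at $x$. If $x$ is interior to a final pool, at least $\epsilon c(x)$ tokens remain on it, and their depth is the value of $d$ for these matches. Hence $\sum d\le\Psi/\epsilon\lesssim M/\epsilon$.
\end{proof}

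\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $\rho=M/\OPT$, which is finite because we stopped the run. By Lemmas~\ref{lem:M2}, \ref{lem:M1} and~\ref{lem:V},
\[
\rho\lesssim\frac B{\OPT}\lesssim k+\frac{\log_2(2N)+\log_2(1+\rho)}{k}.
\]
Any constant multiple of $\log_2(1+\rho)$ is at most $\rho/2+O(1)$. It follows that $\rho$, and then $B/\OPT$, is $O(k+\log(2N)/k)$. By Lemmas~\ref{lem:movement} and~\ref{lem:M1}, the same bound holds for $C/\OPT$ and for the movement divided by $\OPT$.

These bounds do not depend on where the run was stopped. Every contest includes a merge or a recoloring, so it adds at least $1$ to $M+C$. Hence there are finitely many contests.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced} and of Theorem~\ref{thm:excess}, Part 1]
First suppose that the positions are integers. For Theorem~\ref{thm:excess}, take the least power of two $k\ge2$ with $k^2\ge\log_2(1/\epsilon)$. Apply Proposition~\ref{prop:main} and Lemma~\ref{lem:lazy}.

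For Theorem~\ref{thm:balanced}, after the $t$-th arrival use the flow that the algorithm produces on $r_1,\dots,r_t$ with the least power of two $k\ge2$ such that $t\le2^{k^2}$. The run with parameter $k$ is used on at most $2^{k^2}$ riders, and the optimum of a prefix is at most $\OPT$. So this run has movement $O(k)\cdot\OPT$. Switching from one run to the next changes the flow by at most the sum of their movements. The values of $k$ double and the last is $O(\sqrt{\log n})$, so Lemma~\ref{lem:lazy} gives the theorem.

Now let the positions be real. Match each rider to a driver at the same point for as long as this is possible. When it first fails, let $\eta_0$ be the least cost of matching the riders seen so far to the platform's drivers. Then $0<\eta_0\le\OPT$. Put $\eta=\eta_0/\sum_xS(x)$, so that $n\eta\le\OPT$. Round every position to the nearest multiple of $\eta$, and run the integer algorithm from the beginning with $\eta$ as the unit of length. The rounded input still has excess supply $\epsilon$.

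On the riders already served, the flow stays zero and each rider is matched at its own rounded point. So we may take these matches to be the ones already made, and copy the algorithm's matches from then on. Rounding changes the cost of any matching by at most $n\eta\le\OPT$, which affects the ratio only by a constant factor.
\end{proof}

\section{A Lower Bound with Extra Drivers}\label{sec:lower}

We use the random instance of \citet{PS}, with riders arriving in groups. The platform can now spread its unused drivers thinly over many locations, so we count drivers near a group rather than measure the distance to the nearest one.

\begin{proof}[Proof of Theorem~\ref{thm:excess}, Part 2]
Let $H=\lfloor\log_2(1/\epsilon)\rfloor$, $L=2^H$ and $c=\lceil1/\epsilon\rceil$. The benchmark has $c$ drivers at each of the points $1,\dots,L-1$. The platform has $\lceil(1+\epsilon)c\rceil\le(1+2\epsilon)c$ at each. In round $r=1,\dots,H$, divide $[0,L]$ into intervals of length $2^r$. In each interval, a group of $c$ riders arrives at an independent, uniformly random half-integer. There are $c(L-1)$ riders in all.

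Fix an integer $x\in[0,L)$. The number of groups to the left of $x$ has mean $x(1-1/L)$. Its variance is at most $H/4$, because in each round at most one group can fall on either side of $x$. The expected number of groups at $x+1/2$ is less than $1$. On the line, $\OPT$ is the integral of the absolute difference between the counting functions of the riders and of the benchmark's drivers. Therefore
\[
\mathbb E[\OPT]\le cL\big(2+\sqrt H/2\big).
\]

At the start of round $r$, the number of the platform's unused drivers is at most
\[
(1+2\epsilon)c(L-1)-c\big(L-2L/2^r\big)\le3cL/2^r,
\]
where we used $\epsilon L\le1\le L/2^r$. Let $d=2^r/48$. Call a half-integer \emph{served} if at least $c/2$ of these drivers are within distance $d$ of it. Each driver is within distance $d$ of at most $4d$ half-integers. So at most
\[
\frac{(3cL/2^r)\cdot4d}{c/2}=\frac L2
\]
of the $L$ half-integers in $[0,L]$ are served.

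Each half-integer receives a group in round $r$ with probability $2^{-r}$, independently of the state at the start of the round. A group at a point that is not served costs at least $cd/2$. Hence every round has expected cost at least $(L/2)\,2^{-r}\,cd/2=cL/192$. An $\alpha$-competitive algorithm must therefore satisfy
\[
\frac{cLH}{192}\le\alpha\,cL\big(2+\sqrt H/2\big),
\]
so $\alpha=\Omega(\sqrt H)=\Omega(\sqrt{\log(1/\epsilon)})$.
\end{proof}

\end{document}
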